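\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\dodd}{d_{\mathrm{odd}}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{problem}[theo]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{$2$-adic valuations of determinantal degrees\\ and spaces of real matrices of bounded corank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorem of Radon, Hurwitz and Adams, in asymptotic form, from invertible matrices to rectangular, symmetric and skew symmetric real matrices of any bounded corank. The largest dimension of a sphere with an odd map to such matrices is asymptotic to an explicit quantity. It is obtained by factoring the degree of the corresponding determinantal variety, rounding every multiplicity up to an even number, and taking the $2$-adic valuation. The same formula holds for linear spaces, apart from finitely many matrix sizes for each value of this quantity. For example, allowing corank two asymptotically doubles the Radon--Hurwitz number. We also extend the crossing rule of Lax and Friedland--Robbin--Sylvester, in the same sense, to eigenvalues of any fixed multiplicity.
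\end{abstract}

\noindent{\bf Mathematics Subject Classification:} {\it Primary}: 15A03, 55N15; {\it Secondary}: 14M12, 14P25, 15A18, 55P42.

\noindent{\bf Keywords:} Radon--Hurwitz numbers, subspaces of real matrices, degrees of determinantal varieties, $2$-adic valuations, multiple eigenvalues, odd maps.

\section{Introduction}
Two real square matrices of the same odd order always have a singular nontrivial linear combination. For even order $n$ this may fail, to an extent which depends on the $2$-adic valuation $\nu_2(n)$. Write $\nu_2(n)=4i+j$ with $0\le j\le3$. By the work of Radon \cite{Rad}, Hurwitz \cite{Hur} and Adams \cite{Ada}, the largest space of real $n\times n$ matrices whose nonzero members are invertible has dimension
\[
\rho(n)=8i+2^j=2\nu_2(n)+O(1).
\]
We ask what replaces this formula if the matrices may have a kernel of bounded dimension.

Let $a,b,k$ be positive integers, and put $m=k+a$, $n=k+b$. We consider three spaces $\cM$ of real matrices:
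\begin{itemize}
\item[(R)] all $m\times n$ matrices;
\item[(S)] the symmetric $n\times n$ matrices, where $a=b=q$;
\item[(A)] the skew symmetric $n\times n$ matrices, where $a=b=q$ and $k$ is even.
\end{itemize}
Lists of three expressions will refer to these cases, in this order. The matrices of rank at most $k$ in $\cM\otimes\C$ form a variety of codimension $c=ab$, $\binom{q+1}2$, $\binom q2$. We denote its degree by $\gamma$. It was computed by Harris and Tu \cite{HT}.

Let $d_\R$ be the least $d$ such that every $d$-dimensional subspace of $\cM$ contains a nonzero matrix of rank at most $k$, and let $d_\C$ be its complex analogue. Let $\dodd$ be the least $d$ such that every \emph{odd map} $A:S^{d-1}\to\cM$, that is, every continuous map with $A(-x)=-A(x)$, takes a value of rank at most $k$. Then
\[
c+1=d_\C\le d_\R\le\dodd\le\dim\cM+1,
\]
the last inequality being the Borsuk--Ulam theorem.

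If $\gamma$ is odd then $d_\R=d_\C$; see Rees \cite{Rees} and Falikman, Friedland and Loewy \cite{FFL}. Friedland and Libgober \cite{FL} gave a criterion which applies to some even degrees. Friedland and Krattenthaler \cite{FK} determined when $\gamma$ is odd in cases (S) and (A), and studied $\nu_2(\gamma)$ for fixed $q$ and growing $n$. By analogy with $\rho(n)$, they suggested that this valuation should matter for the real problem when the degree is even.

For fixed $a,b$, the rate of growth of $d_\R$ was known only near full rank. Invertible symmetric matrices were treated in \cite{ALP}, rectangular matrices of full rank in \cite{BF}, and corank one in \cite{FFL,CP,Cau}. In particular, Causin \cite{Cau} proved that, if $8$ divides $n$, the largest space of $n\times n$ matrices of rank at least $n-1$ still has dimension $\rho(n)$. As far as we know, no earlier construction with bounded corank grows faster than $2\nu_2$.

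The purpose of this paper is to find the rate of growth for all $a$ and $b$. Put $l=m+n-k$, and for integers $z\in[k,l]$ let
\[
e(z)=\min(a,\,b,\,z-k,\,l-z),\qquad
\mu(z)=e(z),\ \ \lceil e(z)/2\rceil,\ \ \lfloor e(z)/2\rfloor .
\]
Up to a factor independent of $k$, the degree $\gamma$ equals $\prod_z z^{\mu(z)}$; see \S2. Define
\begin{equation}\label{Lam}
r(z)=\lceil\mu(z)/2\rceil,\qquad \Lambda=\Lambda(k)=\sum_{k<z<l}2r(z)\,\nu_2(z).
\end{equation}
Thus $\nu_2(\gamma)-O(1)\le\Lambda\le2\nu_2(\gamma)+O(1)$. Our main result, Theorem~\ref{main}, states that for fixed $a,b$, in all three cases,
\begin{equation}\label{asy}
\dodd=(1+o(1))\,\Lambda\qquad\text{as }\Lambda\to\infty .
\end{equation}
\emph{The same formula holds for $d_\R$, once finitely many $k$ are omitted for each value of $\Lambda$.} For square and for symmetric matrices of corank less than $q$, respectively,
\begin{equation}\label{ex}
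\Lambda=\sum_{|j|<q}2\Bigl\lceil\frac{q-|j|}2\Bigr\rceil\nu_2(n+j),\qquad
\Lambda=\sum_{|j|<q}2\Bigl\lceil\frac{q-|j|}4\Bigr\rceil\nu_2(n+j).
\end{equation}
For instance, let $n=2^Ns$, where $s$ is odd and large in terms of $N$. Then the largest space of $n\times n$ matrices of rank at least $n-2$ has dimension $(4+o(1))N$, asymptotically twice the dimension for rank at least $n-1$.

Lax \cite{Lax} and Friedland, Robbin and Sylvester \cite{FRS} determined the dimension which forces a double eigenvalue in a space of real symmetric matrices. This tells when a symmetric hyperbolic system must have multiple characteristics. We show that the dimension which forces an eigenvalue of multiplicity at least $q$ is given by the second formula in \eqref{ex}, in the same asymptotic sense.

The upper bounds come from a form of the odd degree theorem which is uniform in all parameters. Under congruence conditions on $m,n,k$, Theorem~\ref{upper} gives
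\[
d_\R\le\dodd\le d_\C+\nu_2(\gamma)+3.
\]
The main novelty is the construction for the lower bounds. We represent a suitable $K$-theory class by a direct sum of operators of corank at most one. Each summand is singular only near a set of large codimension, so that few of them are singular at the same point.

Our passage from odd maps to linear spaces enlarges the matrices. It therefore leaves the following question open.

\begin{problem}
Does \eqref{asy} hold for $d_\R$ without exceptions, in particular when $n$ is a power of $2$? Can the error be reduced to $O(1)$?
\end{problem}

The paper is arranged as follows. In \S2 we collect three facts about $\gamma$, and in \S3 we prove the upper bound. The odd maps are constructed in \S4 and made linear in \S5. The main theorem is stated and proved in \S6. Throughout, $K$ denotes complex $K$-theory and $L$ the complexified tautological line bundle on $\RP^{d-1}$. We recall from \cite{Ada} that
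\begin{equation}\label{KRP}
K(\RP^{d-1})=\Z\oplus\bigl(\Z/2^{\lfloor (d-1)/2\rfloor}\bigr)(L-1),\qquad (L-1)^2=-2(L-1).
\end{equation}
Constants in $O(1)$ depend only on $a$ and $b$.

\section{Preliminary results on the degree $\gamma$}

\begin{prop}\label{fact}
The quotient $\gamma/\prod_{k<z<l}z^{\mu(z)}$ does not depend on $k$.
\end{prop}
\begin{proof}
In case (R) we have $\gamma=\prod_{i=1}^a\prod_{j=1}^b\frac{k+i+j-1}{i+j-1}$ by \cite[\S6]{FK}, and $z$ occurs $e(z)$ times in the numerator. In case (S) write $\gamma=\theta_{q,n}$, with $\theta_{0,n}=1$. By the proof of \cite[Prop.~2.1]{FK}, the ratio $\theta_{i+1,n}/\theta_{i,n}$ is a constant times $\prod_{j=0}^i(n-i+2j)$. So $z$ occurs once for each $i\equiv n-z \pmod 2$ with $|n-z|\le i<q$. As $e(z)=q-|n-z|$, there are $\lceil e(z)/2\rceil$ such $i$. In case (A) we have $\gamma=2^{1-q}\theta_{q-1,n}$ by \cite{HT}, which gives $\lfloor e(z)/2\rfloor$.
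\end{proof}

Call $(m,n,k)$ \emph{even} if $m,n,k$ are even and, in cases (S) and (A), $k$ is divisible by $4$. We then write $\gamma'$ and $c'$ for the degree and codimension which belong, in the same case, to $(m/2,n/2,k/2)$.

\begin{prop}\label{double}
If $(m,n,k)$ is even then $\nu_2(\gamma)=2\nu_2(\gamma')$.
\end{prop}
\begin{proof}
Case (R) is part of \cite[Lemma~6.1]{FK}. Let $S(i)$ be the total number of binary ones in $0,1,\dots,i-1$, so that $S(2i)=2S(i)+i$. In cases (S) and (A), for $k=2p$, we have
$\nu_2(\gamma)=S(n)-S(n-p)-S(p)-p$
by \cite[Lemma~2.4 and proof of Theorem~5.3]{FK}. This expression doubles when $n$ and $p$ are doubled.
\end{proof}

Define
\[
\Pi=1,\qquad \prod_{1\le i<j\le b}(x+w_i+w_j),\qquad \prod_{1\le i\le j\le b}(x+w_i+w_j),
\]
and regard $\Gamma(x,w)=\Pi^{-1}\prod_{i=1}^b(x+w_i)^m$ as a power series in $w_1,\dots,w_b$.

\begin{lemma}\label{coef}
The coefficient of $(w_1\cdots w_b)^{n-1}$ in
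$\Gamma(x,w)\prod_{i<j}(w_i-w_j)\prod_i w_i^{i-1}$
is $\gamma x^c$.
\end{lemma}
\begin{proof}
This is the standard computation of the degree, as in \cite{HT}. Let $U$ be the tautological bundle on the Grassmannian of $b$-planes in $\C^n$, and let the $w_i$ be the Chern roots of $U^*$. The restrictions to $U$ of the matrices in $\cM\otimes\C$ form a bundle $\mathcal E$. It is the kernel of a surjection from $\mathrm{Hom}(U,\C^m)$ onto $0$, $\bigwedge^2U^*$, $\mathrm{Sym}^2U^*$. Let $x$ be the hyperplane class of $\mathbb P(\cM\otimes\C)$. Then $\Gamma$ represents the top Chern class of $\mathcal O(1)\otimes\mathcal E$.

The section $(A,U)\mapsto A|_U$ of this bundle is transversal, and its zero set maps birationally onto the variety of matrices of rank at most $k$. Hence the integral of $\Gamma$ over the Grassmannian is $\gamma x^c$. This integral is the coefficient in $\Gamma$ of the Schur function $s_{(n-b,\dots,n-b)}(w)$, which is the coefficient in the statement.
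\end{proof}

\section{Proof of the upper bound}
We use the divisibility of an Euler class in $K$-theory, in the manner of the nonembedding theorems of Atiyah and Hirzebruch \cite{AH}. For a complex bundle $E$ put $\lambda_{\pm1}(E)=\sum_i(\pm1)^i\bigwedge^iE$.

\begin{theo}\label{upper}
If $(m,n,k)$ is even then $\dodd\le d_\C+\nu_2(\gamma)+3$.
\end{theo}
\begin{proof}
Let $A:S^{d-1}\to\cM$ be an odd map whose values have rank greater than $k$. We must show that $d\le c+\nu_2(\gamma)+3$.

Put $h=b/2$ and $P=(\CP^{n-1})^h$. Let $t_i$ be the bundle $\mathcal O(1)$ on the $i$th factor, and let $w_i=t_i+t_i^{-1}-2$. Then
\[
K(P)=\Z[t_1^{\pm1},\dots,t_h^{\pm1}]/(w_1^{n/2},\dots,w_h^{n/2}).
\]
We write $\doteq$ for equality up to a sign and a monomial in the $t_i^{\pm1}$.

Let $Y\subset P$ consist of the points $([v_1],\dots,[v_h])$ with $v_i^\top v_j=0$ for $i\le j$ and $\bar v_i^\top v_j/|v_i|^2=0$ for $i<j$. It is the zero set of a section of
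\[
F=\bigoplus_{i\le j}t_it_j\ \oplus\ \bigoplus_{i<j}t_jt_i^{-1}.
\]
On $Y$, the real and imaginary parts of the $v_i$ are nonzero and orthogonal. They span a subspace $V\subset\R^n$ of dimension $b$. The Gram matrix is a submersion on independent frames, so the section is transversal. We have
\begin{equation}\label{eF}
\lambda_{-1}(F^*)\doteq\prod_i(t_i-t_i^{-1})\prod_{i<j}(w_i-w_j).
\end{equation}

\medskip\noindent\textsc{Step 1.} We express the equation $AV=0$ by a section of a complex bundle $E$ on $Y$. In case (R) we use the vectors $Av_i$, so that $E=\bigoplus_i t_i^{\oplus m}$.

In case (S) let $Q=V^\perp\otimes\C$, whose class is $n-\sum_j(t_j+t_j^{-1})$. We use the projections of the $Av_i$ to $Q$, the numbers $v_i^\top Av_j$ for $i\le j$, and the numbers $\bar v_i^\top Av_j/|v_i|^2$ for $i\le j$. Among the last, the $h$ numbers with $i=j$ are real, and we combine them into $\lceil h/2\rceil$ complex numbers. Thus
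\[
E=\bigoplus_i t_iQ\ \oplus\ F\ \oplus\ \C^{\lceil h/2\rceil}.
\]
Case (A) is the same, except that those $h$ numbers are imaginary and the summands $t_i^2$ of $F$ are omitted.

The operation $\lambda_1$ is multiplicative, and its values are invertible in $K(Y)\otimes\Q$. We use
\[
(1+t_i)^2\doteq4+w_i,\quad (1+t_it_j)(1+t_it_j^{-1})\doteq4+w_i+w_j,\quad 2(1+t_i^2)\doteq4+2w_i .
\]
They give
\begin{equation}\label{eE}
\lambda_1(E)\doteq2^\alpha\,\Gamma'(4,w)\big|_Y\quad\text{in }K(Y)\otimes\Q,\qquad
\alpha=0,\ \ \lceil h/2\rceil-h,\ \ \lceil h/2\rceil,
\end{equation}
where $\Gamma'$ is the series $\Gamma$ for $(m/2,n/2,k/2)$.

\medskip\noindent\textsc{Step 2.} Our section is linear in $A$, and $A(x)V$ is never zero. So $L\otimes E$ has a nowhere vanishing section on $\RP^{d-1}\times Y$. Let $E_0$ and $E_1$ be the sums of the even and the odd exterior powers of $E$. Then
\[
0=\lambda_{-1}(L\otimes E)=(E_0-E_1)-(L-1)E_1 .
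\]
By the K\"unneth theorem \cite{Ati}, $K(\RP^{d-1})\otimes K(Y)$ injects into $K(\RP^{d-1}\times Y)$. Hence \eqref{KRP} shows that $E_0=E_1$ in $K(Y)$, and that $E_1$ is divisible by $2^{\lfloor(d-1)/2\rfloor}$. Therefore $\lambda_1(E)=2E_1$ is divisible by $2^{\lceil d/2\rceil}$.

We apply the Gysin map $K(Y)\to K(P)$. Since $K(P)$ is torsion free, \eqref{eF}, \eqref{eE} and the projection formula yield
\begin{equation}\label{div}
2^\alpha\,\Gamma'(4,w)\prod_{i<j}(w_i-w_j)\prod_i(t_i-t_i^{-1})\ \in\ 2^{\lceil d/2\rceil}K(P).
\end{equation}

\medskip\noindent\textsc{Step 3.} The ring $\Z[t_i^{\pm1}]$ is free over $\Z[w_i]$ with basis $1,t_i$, and $t_i-t_i^{-1}=2t_i-w_i-2$. For $i=1$ apply to \eqref{div} the $\Z[w_1]$-linear map $1\mapsto0$, $t_1\mapsto1$. It sends $t_1-t_1^{-1}$ to $2$. For $i\ge2$ apply the map which sends both $1$ and $t_i$ to $-w_i^{i-2}$. It sends $t_i-t_i^{-1}$ to $w_i^{i-1}$. Finally take the coefficient of $(w_1\cdots w_h)^{n/2-1}$. By Lemma~\ref{coef}, we find that $2^{\lceil d/2\rceil}$ divides $2^{\alpha+1}4^{c'}\gamma'$. Proposition~\ref{double} now gives
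\[
d\le 2+(2\alpha+4c')+\nu_2(\gamma).
\]
In case (R), $2\alpha+4c'=c$. In cases (S) and (A) we have $c=2h^2\pm h$ and $4c'=2h^2\pm2h$, so that $2\alpha+4c'=c+2\lceil h/2\rceil-h\le c+1$.
\end{proof}

\section{Bundle maps with small kernels}
Say that a class $\xi\in K(X)$ \emph{has corank less than $r$} if $\xi=[E]-[F]$ for bundles of equal rank, and some bundle map $E\to F$ has kernel of dimension less than $r$ at every point. This property is preserved by pullback.

Let $\cF$ be the space of Fredholm operators of index zero on a separable complex Hilbert space, based at the identity. It classifies $K$-theory classes of virtual rank zero \cite[Appendix]{Ati}. If $X$ is compact and $\omega:X\to\cF$ has kernels of dimension less than $r$, then its class $[\omega]$ has corank less than $r$. To see this, divide the source by a closed subspace of finite codimension which meets all kernels trivially, and the target by its image. The filtration of $\cF$ by kernel dimension was studied by Koschorke \cite{Kos}; for a self-adjoint relative see \cite{DK}.

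Let $H$ be a topological abelian group of the homotopy type of $\CP^\infty$, with tautological line bundle $\eta$. Let $R=\Sigma^\infty H_+$, a commutative ring spectrum. For $X=\CP^D$, let $u\in R^0(X)$ be the class of the inclusion $X\to H$ minus the class of the constant map. For $D=1$ this defines an element $\beta\in\pi_2R$. The bundle $\eta$ gives a multiplicative map from $R$ to $K$-theory, which sends $u$ to $\eta-1$ and $\beta$ to a Bott generator $\beta_K\in\widetilde K(S^2)$. This map is familiar from the work of Segal \cite{Seg} and Snaith \cite{Sna}.

Our first lemma says that division by $\beta$ is possible at a small cost.

\begin{lemma}\label{frame}
For each $f\ge2$ there is an integer $\kappa_f\ge1$ with the following property. If $D<ft$, then there is a stable map $\varphi:\CP^D_+\to\Sigma^2H_+$ with
\[
\varphi^*(\beta_K\eta)=\kappa_f\,(\eta-1)^t .
\]
\end{lemma}
\begin{proof}
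Let $G\to SU(f)$ be the principal $H$-bundle classified by a generator of $H^3(SU(f);\Z)$, and let $j:H\to G$ be the inclusion of a fibre. The classifying map $SU(f)\to K(\Z,3)$ is obtained by looping $c_2:BSU(f)\to K(\Z,4)$. So, up to homotopy, $G$ is a loop space and $j$ is a loop map. Hence $j$ induces a multiplicative map $j_*:R\to\Sigma^\infty G_+$.

The standard map $\Sigma\CP^{f-1}\to SU(f)$ is an isomorphism on $H^3$. Up to sign, its adjoint therefore lifts the inclusion $\CP^{f-1}\to H$ to the homotopy fibre $\Omega SU(f)$ of $j$. Thus $j_*u$ vanishes on the $(2f-1)$-skeleton of $\CP^D$. The skeletal filtration is multiplicative, so $(j_*u)^t$ vanishes on the $(2ft-1)$-skeleton. That is,
\begin{equation}\label{van}
j_*(u^t)=0\qquad\text{if }D<ft .
\end{equation}

Let $R/\beta$ be the cofibre of the $R$-module map $\beta:\Sigma^2R\to R$, and let $\pi:R\to R/\beta$ be the projection. The spectrum $R$ is of finite type, and $\pi_*R\otimes\Q=H_*(H;\Q)=\Q[\beta]$. Hence $\pi_i(R/\beta)$ is finite for $i>0$.

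Now $SU(f)$ consists of a point and finitely many cells of dimension at least $3$. So the $R$-module $\Sigma^\infty G_+$ is obtained from $R$ by attaching finitely many free $R$-cells of these dimensions. The obstruction to extending a module map with target $R/\beta$ over an $i$-cell lies in the finite group $\pi_{i-1}(R/\beta)$. It vanishes after the map is multiplied by a positive integer. Consequently some multiple $\kappa_f\pi$ factors through $j_*$, where $\kappa_f\ge1$ depends only on $f$.

By \eqref{van}, $\pi_*(\kappa_fu^t)=0$. Thus $\kappa_fu^t=\beta\circ\varphi$ for some $\varphi$. Pulling back $\eta$ gives the assertion.
\end{proof}

Next we raise the connectivity without increasing the corank. For $N\ge1$ put
\[
W_N=\Sigma^2H_+\wedge H^{\wedge(N-1)} .
\]
It has a CW model in which all cells but the base point have dimension at least $2N$. The iterated Hopf construction used in the next proof goes back to Toda \cite{Tod}.

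\begin{lemma}\label{hopf}
There is a based map $\omega:W_N\to\cF$ with kernels of dimension at most one, such that
$[\omega]=\pm\beta_K\eta\otimes(\eta-1)^{\otimes(N-1)}$.
\end{lemma}
\begin{proof}
Let $N=1$. For $y\in\CP^\infty$ let $P_y$ be the orthogonal projection of $\ell^2$ onto the line $y$. For $|\zeta|\le1$ put $\omega(\zeta,y)=1+(\zeta-1)P_y$. These operators have kernels of dimension at most one, and they are unitary for $|\zeta|=1$. The unitary group is contractible \cite{Kui}, so $\omega$ extends by unitary operators over $1\le|\zeta|\le2$, with the value $1$ for $|\zeta|=2$. This is a based map on $\Sigma^2H_+$. Its class is that of $\zeta:\eta\to\eta$, namely $\pm\beta_K\eta$.

The splitting $\Sigma(H_+)\simeq\Sigma H\vee S^1$ gives a map of spaces $\Sigma H\to\Sigma(H_+)$ which pulls back $\eta$ to $\eta-1$. Together with the multiplication of $H$, it gives a map of spaces
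\[
\Sigma^2H_+\wedge H\longrightarrow\Sigma^2H_+\wedge H_+\longrightarrow\Sigma^2H_+
\]
which pulls back $\beta_K\eta$ to $\beta_K\eta\otimes(\eta-1)$. Iterating, we get a map $W_N\to W_1$, which we compose with the map already constructed.
\end{proof}

Lemma~\ref{frame} supplies only a stable map, and stable maps need not preserve the corank. The next lemma bounds the loss.

\begin{lemma}\label{sheets}
Let $\omega$ be as in Lemma~\ref{hopf}, and let $\Phi:\CP^D_+\to W_N$ be a stable map. If $D<rN$, then $\Phi^*[\omega]$ has corank less than $r$.
\end{lemma}
\begin{proof}
Write $X=\CP^D$ and $W=W_N$, and take $M$ large. Let $\cC$ be the space of finite configurations of little cubes in $[0,1]^M$, with disjoint interiors and with labels in $W$. A cube labelled by the base point is discarded. By May's approximation theorem \cite[Theorem~6.1]{May}, there is a weak equivalence of $H$-spaces $\cC\to\Omega^M\Sigma^MW$. So $\Phi$ is represented by a map $g:X\to\cC$.

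Let $\cC_i$ consist of the configurations of at most $i$ cubes. Up to homotopy, $\cC_i$ is obtained from $\cC_{i-1}$ by attaching cells of dimension at least $2Ni$, since each of the $i$ labels contributes at least $2N$. As $\dim X<2Nr$, we may assume that $g(X)\subset\cC_{r-1}$.

For a little cube $I$, let $P_I$ be the orthogonal projection of $L^2([0,1]^M)$ onto the line spanned by the indicator function of $I$. It is norm continuous in $I$, and cubes with disjoint interiors give orthogonal projections. Define $\Theta:\cC\to\cF$ by the operators
\[
\Theta\bigl((I_1,y_1),\dots,(I_i,y_i)\bigr)=1+\sum_{s=1}^iP_{I_s}\otimes\bigl(\omega(y_s)-1\bigr)
\]
on $L^2([0,1]^M)\otimes\ell^2$. Each is the direct sum of the $\omega(y_s)$ and an identity operator. Hence $g^*[\Theta]$ has corank less than $r$.

It remains to identify this class. Let $\omega'\in\widetilde K(\cC)$ be the pullback of $[\omega]$ under the evaluation map $\Sigma^M\Omega^M\Sigma^MW\to\Sigma^MW$. Then $g^*\omega'=\Phi^*[\omega]$. Both $[\Theta]$ and $\omega'$ restrict to $[\omega]$ on $W$, and both are primitive for the product of $\cC$, which is juxtaposition. So their Chern characters agree on the subalgebra of $H_*(\cC;\Q)$ generated by $H_*(W;\Q)$. The rational homology of $\Omega^\infty\Sigma^\infty W$ is generated by that of $W$. For large $M$ this subalgebra therefore contains everything in degrees at most $2D$. Since the Chern character is injective on $K(X)$, we get $g^*[\Theta]=\Phi^*[\omega]$.
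\end{proof}

\begin{theo}\label{oddmaps}
Let $r\ge1$ and $0<\varepsilon<1$. There is a constant $C$ such that, whenever
\begin{equation}\label{range}
1\le d\le(1-\varepsilon)\,2r\,\nu_2(p)-C,
\end{equation}
there is an odd map from $S^{d-1}$ to the complex $p\times p$ matrices of rank greater than $p-r$.
\end{theo}
\begin{proof}
Fix $f\ge2$ with $(1+r/f)(1-\varepsilon)\le1$. Put
\[
N=\lceil d/2r\rceil,\qquad D=rN-1,\qquad t=\lceil rN/f\rceil .
\]
Then $t+N\le(1+r/f)(d/2r+1)+1$. So for large $C$, condition \eqref{range} implies
\begin{equation}\label{big}
\nu_2(p)\ge\nu_2(\kappa_f)+t+N,\qquad p\ge d+r .
\end{equation}

Smash the map $\varphi$ of Lemma~\ref{frame} with $N-1$ copies of the inclusion $\CP^D_+\to H$, and compose with the diagonal. We obtain a stable map $\Phi:\CP^D_+\to W_N$ with
\[
\Phi^*[\omega]=\pm\kappa_f(\eta-1)^{t+N-1}.
\]
By Lemma~\ref{sheets}, applied to the multiples of $\Phi$, every multiple of this class has corank less than $r$.

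Since $d\le2D+2$, there is a map $\RP^{d-1}\subset\RP^{2D+1}\to\CP^D$ which pulls back $\eta$ to $L$. By \eqref{KRP}, our class pulls back to $\pm\kappa_f2^{t+N-2}(L-1)$. The order of $L-1$ is a power of $2$, so by \eqref{big} the class $p(1-L)$ is a multiple of this one. Hence there is a bundle map $\psi:E\to F$ over $\RP^{d-1}$, with kernels of dimension less than $r$, such that $[E]-[F]=p(1-L)$.

Adding an identity map, we may assume that $E$ is trivial of rank at least $p$. The condition on the kernels is open, so we may also take $\psi$ smooth. Suppose that the rank of $E$ exceeds $p$. Locally $\psi$ has at least $d$ independent rows, by \eqref{big}. So for a generic section $s$ of $E$, the section $\psi s$ vanishes nowhere. Dividing $E$ and $F$ by the trivial line bundles spanned by $s$ and $\psi s$ does not change the dimensions of the kernels.

Repeating this, we arrive at $[E]=p$ and $[F]=pL$. As $p\ge d$, bundles of rank $p$ on $\RP^{d-1}$ are determined by their classes. We have thus obtained a bundle map $\C^p\to L^{\oplus p}$, which is the same as an odd map on $S^{d-1}$.
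\end{proof}

\section{From odd maps to linear spaces}
A real $m\times n$ matrix has $\min(m,n)$ singular values $\sigma_1\le\sigma_2\le\cdots$. For an integer $\tau\ge0$, call it \emph{$\tau$-good} if at most $\tau$ of these vanish and no $\tau+2$ of them coincide. This is an open condition.

The next lemma adapts Higman's linearization trick \cite{Hig}, with Clifford matrices in place of identity blocks. Compare also Lam's work on skew-linear and bilinear maps \cite{Lam}.

\begin{lemma}\label{lin}
Suppose that there is an odd map $B$ from $S^{d-1}$ to the $\tau$-good $m\times n$ matrices. Then for every sufficiently large multiple $g$ of $2^d$ there is a linear map from $\R^d$ to the $(m+g)\times(n+g)$ matrices whose values on $S^{d-1}$ are $\tau$-good.
\end{lemma}
\begin{proof}
We work on the unit sphere. By approximation, we may assume that the entries of $B$ are linear combinations of monomials of odd degree. Multiplying by $|x|^2$, we may assume that these degrees are at least $3$.

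Let $J_1,\dots,J_d$ be anticommuting real symmetric involutions of size $2^d$, and put $J=\sum x_iJ_i$. Then $J^{-1}=J$. Fix a unit vector $v$ and let $v_i=J_iv$, so that $v_i^\top Jv=x_i$.

Given a monomial $x_{i_0}x_{i_1}\cdots x_{i_{2s}}$, form the $s\times s$ block matrix $Z$ with $J$ on the diagonal, with $-x_{i_{2j}}vv_{i_{2j+1}}^\top$ in position $(j,j+1)$, and with zeros elsewhere. It is linear in $x$ and invertible, and
\[
x_{i_0}v_{i_1}^\top\,(Z^{-1})_{1,s}\,v\,x_{i_{2s}}=x_{i_0}x_{i_1}\cdots x_{i_{2s}} .
\]
Taking the direct sum over all monomials in all entries, we get
\[
B=UZ^{-1}V .
\]
Here $U,Z,V$ are linear in $x$, and $Z$ is block upper triangular with diagonal blocks $J$. By adding further blocks $J$, we may take for the size $g$ of $Z$ any large multiple of $2^d$.

We may multiply $Z$ on either side by constant invertible matrices, if we adjust $U$ and $V$. A diagonal conjugation makes the blocks above the diagonal arbitrarily small, so that $Z$ is uniformly close to an orthogonal matrix. After multiplication by $\mathrm{diag}(1,2,\dots,g)$, the singular values of $Z$ are then distinct at every point.

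For $T>0$ consider the linear map
\[
\begin{pmatrix}0&-TU\\ TV&T^2Z\end{pmatrix}
=\begin{pmatrix}I&-T^{-1}UZ^{-1}\\0&I\end{pmatrix}
\begin{pmatrix}B&0\\0&T^2Z\end{pmatrix}
\begin{pmatrix}I&0\\T^{-1}Z^{-1}V&I\end{pmatrix}.
\]
By compactness there is a $\vartheta<1$ such that, for all large $T$ and all $x$, the singular values of the middle factor satisfy $\sigma_{\tau+1}>0$ and $\sigma_i\le\vartheta\sigma_{i+\tau+1}$ for all $i$. The outer factors change each singular value by a factor which tends to $1$ uniformly as $T\to\infty$. So the product is $\tau$-good for large $T$.
\end{proof}

\begin{prop}\label{good}
Let $r\ge1$, $j\in\Z$ and $0<\varepsilon<1$. There is a constant $C$ such that, whenever \eqref{range} holds, there is an odd map from $S^{d-1}$ to the $(2r-2)$-good real $p\times(p+j)$ matrices. For each $d$, the map can be chosen linear for all but finitely many of these $p$.
\end{prop}
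\begin{proof}
Put $\tau=2r-2$, and take $C$ so large that $p$ is even and $p>|j|+\tau$. Theorem~\ref{oddmaps}, applied to $p/2$, gives an odd map $B$ to the real $p\times p$ matrices of corank at most $\tau$.

Choose $\delta>0$ such that at most $\tau$ eigenvalues of $B^\top B$ are less than $\delta$, at every point. Let $\phi(s)=\max(s,\delta)^{-1/2}$ and $\Delta=\mathrm{diag}(1,2,\dots,p)$. The map $B_1=B\,\phi(B^\top B)\Delta$ is odd and has corank at most $\tau$. Moreover $B_1^\top B_1-\Delta^2$ has rank at most $\tau$. So the eigenvalues of $B_1^\top B_1$ have multiplicity at most $\tau+1$, and $B_1$ is $\tau$-good. The same argument applies after columns are deleted, and appending zero columns does not change the singular values. This proves the first assertion.

For the second, fix $d$. In each residue class modulo $2^d$ which contains an admissible $p$, apply Lemma~\ref{lin} to one such $p$. This covers all large members of the class.
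\end{proof}

\section{Proof of the asymptotic formula}
We can now state the main result in full.

\begin{theo}\label{main}
Fix one of the cases {\rm(R)}, {\rm(S)}, {\rm(A)} and the numbers $a,b$. Let $k$ vary, and define $\Lambda(k)$ by \eqref{Lam}.
\begin{enumerate}
\item[\rm(1)] For all $k$ we have $d_\R\le\dodd\le\Lambda(k)+O(1)$.
\item[\rm(2)] For each $0<\varepsilon<1$ there is a constant $C$ such that $\dodd\ge(1-\varepsilon)\Lambda(k)-C$ for all $k$.
\item[\rm(3)] With the same $C$, for each $v$ we have $d_\R\ge(1-\varepsilon)v-C$ for all but finitely many $k$ with $\Lambda(k)=v$.
\item[\rm(4)] In case {\rm(S)} with $q\ge2$, these assertions remain true if, in the definitions of $d_\R$ and $\dodd$, having rank at most $k$ is replaced by having an eigenvalue of multiplicity at least $q$.
\end{enumerate}
\end{theo}
\begin{proof}
Choose an integer $z\in[k,l]$ with $\nu_2(z)$ maximal. It is even, since $l-k=a+b\ge2$. Every other integer $y\in[k,l]$ has $\nu_2(y)\le\nu_2(y-z)\le\log_2(a+b)$. Writing $e=e(z)$ and $r=r(z)$, we obtain
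\begin{equation}\label{one}
\Lambda=2r\,\nu_2(z)+O(1).
\end{equation}
Here $r=\lceil e/2\rceil$ in case (R). In the other two cases $r(y)=\lceil e(y)/4\rceil$ for every even $y$, because $e(y)$ is then even in case (A).

\medskip\noindent\textsc{Upper bound, case (R).} We may assume that $k$ is large. Appending a zero row or column does not decrease $\dodd$. Neither does deleting a row or column while lowering $k$ by one. Keep $z$ fixed and consider the pairs $(a,b)$ and $(z-k,l-z)$, which have equal sums. Each of the four operations adds $1$ to one entry of each pair, and all four choices occur.

Round the four entries up to even numbers. If the sums now differ, then one pair consisted of even numbers and the other of odd numbers. In that event add $2$ to a largest entry of the pair that was even. The result can be reached by our operations. It is an even triple, with interval $[k_1,l_1]\subset[k-2,l+2]$, and the minimum of its four entries is $2\lceil e/2\rceil=2r$.

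As $k_1$ and $l_1$ are even, every even integer strictly between them lies in $[k,l]$. By Proposition~\ref{fact}, the new degree has valuation $2r\nu_2(z)+O(1)$. Now (1) follows from Theorem~\ref{upper} and \eqref{one}.

\medskip\noindent\textsc{Upper bound, cases (S) and (A).} Again let $k$ be large. We have $k\equiv l\pmod2$. If both are odd, lower $k$ by one, which raises $l$ by one. Deleting the last row and column allows us to lower $k$ by $2$ with $l$ fixed. Appending a zero row and column raises $l$ by $2$ with $k$ fixed. None of these operations decreases $\dodd$. So we may round $k$ down and $l$ up to multiples of $4$, which gives an even triple.

The multiples $y$ of $4$ in the open interval are the same as before. For each of them the new value of $\mu(y)$ is $2\lceil e(y)/4\rceil=2r(y)$. Hence the new degree has valuation $\Lambda+O(1)$, and Theorem~\ref{upper} gives (1).

\medskip\noindent\textsc{Lower bounds.} Put $d=\lfloor(1-\varepsilon)\Lambda-C\rfloor$ with $C$ large. We may assume that $d\ge1$, and then $r\ge1$ by \eqref{one}. Only finitely many values of $r$ and $n-z$ occur. So, again by \eqref{one}, Proposition~\ref{good} applies in what follows if $C$ is large enough.

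In case (R), take its map for $p=z$ and $j=0$. Bring the matrices to size $m\times n$ by deleting rows and columns or by appending zero ones. The resulting rank is at least
\[
\min(z,\,m,\,n,\,m+n-z)-(2r-2)=k+e-(2r-2)>k .
\]

In cases (S) and (A), take its map $B$ for $p=z/2$ and $j=n-z$, and form the $n\times n$ matrix
\[
A=\begin{pmatrix}0&B\\ \pm B^\top&0\end{pmatrix}.
\]
Its rank is at least
\[
\min(z,\,2n-z)-(4r-4)=k+e-(4r-4)>k .
\]
Thus $\dodd\ge d+1$ in all cases, which proves (2).

If $\Lambda=v$ is fixed then so is $d$, and these maps can be chosen linear for all but finitely many $k$. They vanish nowhere on the sphere, so their images are subspaces of dimension $d$. This proves (3).

\medskip\noindent\textsc{Multiple eigenvalues.} A symmetric matrix of rank at most $k$ has the eigenvalue $0$ with multiplicity at least $q$. So the upper bound carries over. In the symmetric matrix $A$ just constructed, the eigenvalue $0$ has multiplicity less than $q$. The other eigenvalues are the positive singular values of $B$ and their negatives. Since $B$ is $(2r-2)$-good and $r\le(q+3)/4$, their multiplicities are at most $2r-1\le(q+1)/2<q$. So the lower bounds carry over too, and (4) follows.
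\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ada} J.~F. Adams, Vector fields on spheres, \emph{Ann. of Math.} 75 (1962), 603--632.
\bibitem{ALP} J.~F. Adams, P.~D. Lax and R.~S. Phillips, On matrices whose real linear combinations are nonsingular, \emph{Proc. Amer. Math. Soc.} 16 (1965), 318--322.
\bibitem{Ati} M.~F. Atiyah, \emph{$K$-theory}, Benjamin, New York, 1967.
\bibitem{AH} M.~F. Atiyah and F. Hirzebruch, Quelques th\'eor\`emes de non-plongement pour les vari\'et\'es diff\'erentiables, \emph{Bull. Soc. Math. France} 87 (1959), 383--396.
\bibitem{BF} M.~A. Berger and S. Friedland, The generalized Radon--Hurwitz numbers, \emph{Compositio Math.} 59 (1986), 113--146.
\bibitem{Cau} A. Causin, On the dimension of some real, bounded rank, matrix spaces, arXiv:0911.1810.
\bibitem{CP} A. Causin and G.~P. Pirola, A note on spaces of symmetric matrices, arXiv:math/0702270.
\bibitem{DK} R.~G. Douglas and J. Kaminker, Spectral multiplicity and odd $K$-theory, arXiv:0801.2815.
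\bibitem{FFL} D. Falikman, S. Friedland and R. Loewy, On spaces of matrices containing a nonzero matrix of bounded rank, \emph{Pacific J. Math.} 207 (2002), 157--176.
\bibitem{FK} S. Friedland and C. Krattenthaler, $2$-adic valuations of certain ratios of products of factorials and applications, \emph{Linear Algebra Appl.} 426 (2007), 159--189. Numbering follows the preprint of August 2005.
\bibitem{FL} S. Friedland and A. Libgober, Generalizations of the odd degree theorem and applications, \emph{Israel J. Math.} 136 (2003), 353--371.
\bibitem{FRS} S. Friedland, J.~W. Robbin and J.~H. Sylvester, On the crossing rule, \emph{Comm. Pure Appl. Math.} 37 (1984), 19--37.
\bibitem{HT} J. Harris and L.~W. Tu, On symmetric and skew-symmetric determinantal varieties, \emph{Topology} 23 (1984), 71--84.
\bibitem{Hig} G. Higman, The units of group-rings, \emph{Proc. London Math. Soc.} 46 (1940), 231--248.
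\bibitem{Hur} A. Hurwitz, \"Uber die Komposition der quadratischen Formen, \emph{Math. Ann.} 88 (1923), 1--25.
\bibitem{Kos} U. Koschorke, Infinite dimensional $K$-theory and characteristic classes of Fredholm bundle maps, \emph{Proc. Sympos. Pure Math.} 15 (1970), 95--133.
\bibitem{Kui} N.~H. Kuiper, The homotopy type of the unitary group of Hilbert space, \emph{Topology} 3 (1965), 19--30.
\bibitem{Lam} K.~Y. Lam, On bilinear and skew-linear maps that are non-singular, \emph{Quart. J. Math. Oxford} 19 (1968), 281--288.
\bibitem{Lax} P.~D. Lax, The multiplicity of eigenvalues, \emph{Bull. Amer. Math. Soc.} 6 (1982), 213--214.
\bibitem{May} J.~P. May, \emph{The Geometry of Iterated Loop Spaces}, Lecture Notes in Math. 271, Springer, 1972.
\bibitem{Rad} J. Radon, Lineare Scharen orthogonaler Matrizen, \emph{Abh. Math. Sem. Univ. Hamburg} 1 (1922), 1--14.
\bibitem{Rees} E.~G. Rees, Linear spaces of real matrices of large rank, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 126 (1996), 147--151.
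\bibitem{Seg} G. Segal, The stable homotopy of complex projective space, \emph{Quart. J. Math. Oxford} 24 (1973), 1--5.
\bibitem{Sna} V. Snaith, Localized stable homotopy of some classifying spaces, \emph{Math. Proc. Cambridge Philos. Soc.} 89 (1981), 325--330.
\bibitem{Tod} H. Toda, A topological proof of theorems of Bott and Borel--Hirzebruch for homotopy groups of unitary groups, \emph{Mem. Coll. Sci. Univ. Kyoto Ser. A} 32 (1959), 103--119.
\end{thebibliography}
\end{document}
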